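\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,enumerate}

\title[Natural codings of complexity $2n+1$]{Every minimal translation of the two-torus has a natural coding of complexity $2n+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Symbolic dynamics; discrepancy; factor complexity; toral translation; natural coding; multidimensional continued fraction}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\balpha}{\boldsymbol{\alpha}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bt}{\mathbf{t}}
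\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ha}{\mathtt{a}}
\newcommand{\hA}{\mathtt{A}}
\newcommand{\hb}{\mathtt{b}}
\newcommand{\hB}{\mathtt{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\card}{\operatorname{card}}

\begin{document}
\begin{abstract}
Sturmian sequences code every irrational rotation of the circle with the least possible factor complexity and with uniformly bounded discrepancy. We prove the corresponding statement in dimension two, with no exceptional set. Every minimal translation of $\T^2$ has a bounded natural coding on three letters whose factor complexity is exactly $2n+1$, whose letter discrepancy is bounded by an absolute constant, and in which every factor has finite discrepancy. This was known for almost every translation, without a uniform bound. The codings come from an explicit continued fraction algorithm that converges strongly at every totally irrational vector. We also show that, if the complexity is relaxed to $2n+O(1)$, then the discrepancy can be brought arbitrarily close to the optimum in the chairman assignment problem.
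\end{abstract}

\maketitle

\section{Introduction}

In the chairman assignment problem, one is given a \emph{frequency vector} $\balpha\in(0,1)^d$, with $\sum_i\alpha_i=1$, and one looks for a sequence $u\in\{1,\dots,d\}^{\N}$ whose \emph{discrepancy}
\[
\Delta_{\balpha}(u)=\max_{i}\,\sup_{n\in\N}\big|\card\{0\le k<n : u_k=i\}-n\alpha_i\big|
\]
is small. By results of Meijer \cite{Mei73} and Tijdeman \cite{Tij80}, one can always achieve $\Delta_{\balpha}(u)\le 1-\frac1{2d-2}$. Following \cite{BCCSY}, such sequences are called \emph{fairly distributed}. One would also like $u$ to be simple, in the sense that the number $p_u(n)$ of its factors of length $n$ is small. If $\balpha$ is \emph{totally irrational}, that is, if its entries are rationally independent, then any sequence with these frequencies satisfies $p_u(n)\ge(d-1)n+1$, by another theorem of Tijdeman \cite{Tij99}. The same bound holds for the natural codings of minimal translations of $\T^{d-1}$ \cite{BB13}.

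For $d=2$, the two requirements are compatible. For every irrational frequency, the Sturmian sequences of Morse and Hedlund \cite{MH40} have complexity $n+1$, have discrepancy at most~$1$, and are natural codings of a rotation of the circle. This paper is about the same question for $d=3$, where the rotation is replaced by the translation
\[
T_{\balpha}:\ \T^2\to\T^2,\qquad \bx\mapsto\bx+(\alpha_1,\alpha_2).
\]

Two kinds of constructions have been studied. Those of the first kind use polygonal partitions. They include cubic billiard sequences \cite{AMST94}, Chevallier's codings \cite{Che09}, and the sequences produced by Tijdeman's algorithm, which Berth\'e, Carton, Chevallier, Steiner and Yassawi \cite{BCCSY} identified as natural codings. They work for every totally irrational $\balpha$, but their complexity is quadratic.

Those of the second kind use substitutions and lead to fractal partitions. They originate in Rauzy's coding of one cubic translation by the Tribonacci sequence \cite{Rau82}. The Arnoux--Rauzy sequences \cite{AR91} extend this example, but only reach a null set of frequencies. Berth\'e and Labb\'e \cite{BL11} asked whether every translation has a Rauzy fractal that tiles periodically and comes from a sequence of linear complexity. Cassaigne, Labb\'e and Leroy \cite{CLL17} stated the problem of finding, for \emph{all} letter frequencies, ternary sequences of complexity $2n+1$ with finite discrepancy, and they solved it for almost all frequencies in \cite{CLL22}. Berth\'e, Steiner and Thuswaldner \cite{BST23} and, independently, Pytheas Fogg and No\^us \cite{PFN} proved that these sequences are natural codings for almost every translation of~$\T^2$.

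These last results are the closest to ours. Their proofs rest on the ergodic theory of a continued fraction algorithm, and the exceptional sets are really there: the Arnoux--Rauzy, Brun and Cassaigne--Selmer algorithms all produce some sequences of infinite discrepancy; see \cite{CFZ00,DHS13,And21,CLL22}. We remove the exceptional set by changing the algorithm.

\begin{theorem}\label{t:main}
Let $\balpha\in(0,1)^3$ be any totally irrational frequency vector. Then $T_{\balpha}$ has a bounded natural coding $u\in\{1,2,3\}^{\N}$ such that
\[
p_u(n)=2n+1\quad\text{for all } n\in\N,\qquad\text{and}\qquad \Delta_{\balpha}(u)\le135 .
\]
Moreover, every factor of $u$ has finite discrepancy, and the shift generated by $u$ is minimal and uniquely ergodic, with purely discrete spectrum.
\end{theorem}

Up to the signs of the coordinates, any minimal translation of $\T^2$ is a translation by a vector of $(0,\frac12)^2$. Hence the theorem applies to all of them. The complexity is the least possible, whereas the constant $135$ has not been optimized. Since this constant does not depend on~$\balpha$, we can pass to the limit, which solves the problem of \cite{CLL17} for all frequencies.

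\begin{corollary}\label{c:all}
For every $\balpha\in[0,1]^3$ with $\alpha_1+\alpha_2+\alpha_3=1$, there is a sequence $u$ with $\Delta_{\balpha}(u)\le135$ and $p_u(n)\le2n+1$ for all $n$.
\end{corollary}

The authors of \cite[Section~5]{BCCSY} suggest that lowering the complexity has a price in discrepancy, and they ask whether fair distribution forces a complexity of order $n^{d-1}$. Theorem~\ref{t:main} shows that, on three letters, this price is bounded. It vanishes as soon as an additive constant is allowed in the complexity, the slope remaining optimal.

\begin{theorem}\label{t:fair}
Let $\balpha\in(0,1)^3$ be a totally irrational frequency vector, let $\Delta^*_{\balpha}$ be the infimum of $\Delta_{\balpha}$ over all sequences, and let $\eps>0$. Then $T_{\balpha}$ has a bounded natural coding $u$ such that $\Delta_{\balpha}(u)\le\Delta^*_{\balpha}+\eps$ and $p_u(n)-2n$ is eventually constant. In particular, $u$ can be chosen fairly distributed.
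\end{theorem}

Let us explain the method. We spell each of the three letters with two binary symbols, so that a ternary sequence becomes an interleaving of two binary sequences. We then renormalize interleavings. As in the multiplicative Brun algorithm, one step divides by the second largest frequency. However, the occurrences of the most frequent letter are shared between \emph{both} other letters, in a proportion governed by an integer parameter~$m$. A single inequality on $m$ guarantees the complexity $2n+1$. Within the range that it allows, we choose $m$ so that the discrepancies of the two binary sequences are transformed by a substochastic $2\times2$ matrix, with errors that the contraction absorbs. This replaces the usual appeal to a negative Lyapunov exponent. Finally, the same matrices control how much the image of a word changes when two adjacent letters are exchanged. From this we deduce that the Rauzy fractal tiles.

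The paper is organized as follows. Section~\ref{s:notation} contains the definitions and two general facts. In Section~\ref{s:cons} we define the algorithm and bound the discrepancy. The factor complexity and the tiling property are treated in Section~\ref{s:proof}, where the proofs are completed. Section~\ref{s:comments} lists some questions, among them the case $d\ge4$, which we do not settle.

\section{Notation and basic definitions}\label{s:notation}

\subsection{Word combinatorics and symbolic dynamics}
A word or sequence is \emph{ternary} if it is written over $\{1,2,3\}$. For a ternary word $w$, we write $|w|$ for its length, $|w|_i$ for the number of occurrences of $i$, and $\bp(w)=(|w|_1,|w|_2,|w|_3)$ for its \emph{Parikh vector}. We put $w_{[j,k)}=w_j\cdots w_{k-1}$. The set of factors of a sequence $u$ is $\mathcal L(u)$. A factor $w$ has \emph{finite discrepancy} if, for some number $f$, the number of its occurrences in $u_{[0,n)}$ is $nf+O(1)$. The \emph{incidence matrix} of a substitution $\psi$ on $\{1,2,3\}$ has columns $\bp(\psi(1)),\bp(\psi(2)),\bp(\psi(3))$. Throughout, $\|\cdot\|$ is the supremum norm and $\bone=(1,1,1)$.

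The first part of the next lemma is essentially due to Tijdeman \cite{Tij99}; see \cite{And26} for an algebraic treatment by Andrieu and Cassaigne. The second part is proved for dendric shifts in \cite{BC19}. We include a short argument.

\begin{lemma}\label{l:rauzygraph}
Let $\balpha\in(0,1)^3$ be totally irrational and $\Delta_{\balpha}(u)<\infty$. Then $p_u(n+1)-p_u(n)\ge2$ for all $n\ge0$. If equality holds for some $n$, then every factor of length $n+1$ has finite discrepancy.
\end{lemma}

\begin{proof}
Consider the graph whose vertices are the factors of length $n$, each factor of length $n+1$ being an edge from its prefix to its suffix. It is connected, since $u$ defines a path through all the edges. The space of rational-valued functions on the edges, modulo coboundaries, thus has dimension $p_u(n+1)-p_u(n)+1$. Let $f_i$ be the indicator function of the edges that begin with the letter $i$. If $\sum_ic_if_i$ is a coboundary, then its sums along $u$ are bounded, so $\sum_ic_i\alpha_i=0$ and all the $c_i$ vanish. Hence the dimension is at least~$3$. If it equals~$3$, then the indicator function of any edge is a combination of the $f_i$ plus a coboundary, which gives the second claim.
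\end{proof}

\subsection{Toral translations and natural codings}
Let $\Lambda=\Z^3\cap\bone^\perp$, and normalize the Lebesgue measure of the plane $\bone^\perp$ so that $\Lambda$ has covolume~$1$. Let
\[
\pi_{\balpha}(\bx)=\bx-\langle\bone,\bx\rangle\balpha
\]
be the projection onto $\bone^\perp$ along $\balpha$. We call $\langle\bone,\bx\rangle$ the \emph{height} of $\bx$. The three vectors $\bt_i=\balpha-\be_i$ are congruent modulo $\Lambda$. Dropping the last coordinate identifies the translation by $\bt_i$ on $\bone^\perp/\Lambda$ with $T_{\balpha}$. The following is the notion used in \cite{BST23,BCCSY}.

\begin{definition}\label{d:nc}
A \emph{bounded natural partition} for $T_{\balpha}$ is a triple of compact sets $P_1,P_2,P_3\subset\bone^\perp$, with union $P$, such that:
\begin{enumerate}
\item $P+\Lambda=\bone^\perp$, and $P\cap(P+\bn)$ is null for all $\bn\in\Lambda\setminus\{\mathbf 0\}$;
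\item each $P_i$ is the closure of its interior and has null boundary, and $P_i\cap P_j$ is null for $i\ne j$;
\item $P_i+\bt_i\subset P$ for all $i$.
\end{enumerate}
A sequence $u$ is the \emph{bounded natural coding} of a point $\bx$ if $\bx+\bt_{u_0}+\dots+\bt_{u_{k-1}}$ lies in the interior of $P_{u_k}$ for all $k\in\N$.
\end{definition}

A natural coding of a minimal translation generates a shift that is minimal and uniquely ergodic, with purely discrete spectrum \cite[Lemma~5.12]{BST23}.

\subsection{From Rauzy fractals to natural partitions}
If $\Delta_{\balpha}(u)<\infty$, the \emph{Rauzy fractal} of $u$ is the compact set
\[
R(u)=\overline{\{k\balpha-\bp(u_{[0,k)}) : k\in\N\}}\subset\bone^\perp .
\]
The following standard argument reduces the construction of a natural coding to a bound on its area.

\begin{proposition}\label{p:partition}
Let $\balpha$ be totally irrational, $\Delta_{\balpha}(u)<\infty$ and $R=R(u)$. Then $R+\Lambda=\bone^\perp$. If $\Leb(R)\le1$, then there is a bounded natural partition for which almost every $\bx\in R$ has a natural coding $v$ with
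\[
\mathcal L(v)\subset\mathcal L(u)\qquad\text{and}\qquad\Delta_{\balpha}(v)\le\max_{\by\in R}\|\by-\bx\| .
\]
\end{proposition}

\begin{proof}
The points $\bx_k=k\balpha-\bp(u_{[0,k)})$ are congruent to $k\bt_1$, so they are dense modulo $\Lambda$. As $R$ is compact, $R+\Lambda=\bone^\perp$.

Assume that $\Leb(R)\le1$. Then the sets $R\cap(R+\bn)$, $\bn\in\Lambda\setminus\{\mathbf0\}$, are null. They cover $\partial R$, since the covering of the plane is locally finite. Let $R_i$ be the closure of $\{\bx_k:u_k=i\}$, so that $R=\bigcup_iR_i$ and $R_i+\bt_i\subset R$. For $i\neq j$, the set $R_i\cap R_j\subset(R-\bt_i)\cap(R-\bt_j)$ is null. Therefore $\partial R_i\subset\partial R\cup\bigcup_{j\ne i}(R_i\cap R_j)$ is null too.

Let $P_i$ be the closure of the interior of $R_i$. Then $\partial P_i\subset\partial R_i$, and $P=\bigcup_iP_i$ is a closed subset of $R$ of full measure. So $P$ contains every open set contained in $R$, which gives $P_i+\bt_i\subset P$. Moreover, the closed set $P+\Lambda$ has full measure, so it is the whole plane. Thus $(P_1,P_2,P_3)$ is a bounded natural partition.

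Let $\bx\in R$ lie outside the null set $\bigcup_i\partial R_i+\Lambda+\Z\bt_1$. Choose indices $k_l$ such that $\bx_{k_l}\to\bx$ and such that $u_{k_l}u_{k_l+1}\cdots$ converges to a sequence $v$. Then $\mathcal L(v)\subset\mathcal L(u)$. For each $k$, the point $\bx+k\balpha-\bp(v_{[0,k)})=\lim_l\bx_{k_l+k}$ lies in $R_{v_k}$ and not on its boundary. This proves the remaining claims.
\end{proof}

\section{A construction of sequences with bounded discrepancy}\label{s:cons}

\subsection{Strategy}
We use four \emph{half-letters}, grouped into the two \emph{pairs} $\{\ha,\hA\}$ and $\{\hb,\hB\}$. We call $\hA$ and $\hB$ \emph{capitals}. A word in the half-letters is \emph{alternating} if consecutive half-letters never belong to the same pair. Ternary words are viewed as alternating words through the spelling
\[
1=\ha\hb,\qquad 2=\hA\hb,\qquad 3=\hA\hB .
\]
If the letters have frequencies $(1-s,s-t,t)$, then $\hA$ has frequency $s$ within its pair, and $\hB$ has frequency $t$ within its pair.

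We shall build a ternary sequence from three blocks, each of which is a letter $2$ or $3$ followed by a run of $1$'s. The more frequent of the letters $2$ and $3$ starts a block that is either short or long. Between two such blocks, a block of fixed length starting with the other letter is either absent or present. These two binary choices alternate, so they form a new alternating sequence, to which we apply the same procedure. Within each pair we are free to decide which symbol is the capital, and we use this freedom to keep $s<\frac12$.

\subsection{The algorithm}
Fix a totally irrational frequency vector $\balpha\in(0,1)^3$. By symmetry, we may assume that $\alpha_1>\alpha_2>\alpha_3$. We define totally irrational frequency vectors
\[
\balpha^{(n)}=(1-s_n,\ s_n-t_n,\ t_n),\qquad n\in\N,
\]
with $\balpha^{(0)}=\balpha$ and $s_n<\frac12$ for $n\ge1$. The index $n$ is omitted when a single step is considered. Step $n$ is of one of two types:
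\[
\begin{array}{llll}
\text{type I, if } 2t<s:&\quad (i,j)=(2,3),&\quad\theta=s-t,&\quad m=\lfloor 1/s\rfloor;\\[3pt]
\text{type II, if } 2t>s:&\quad (i,j)=(3,2),&\quad\theta=t,&\quad m=\lfloor 1/(s+t)\rfloor.
\end{array}
\]
Thus $i$ has frequency $\theta$, and $j$ has frequency $s-\theta<\theta$. Step $0$ is of type~I. Define $q\in\N$ and $\xi,\eta\in[0,1)$ by
\begin{equation}\label{e:q}
q+\xi=m+\frac{1-ms}{\theta},\qquad \eta=\frac{s-\theta}{\theta}.
\end{equation}
We have $1-ms\ge0$ in type I and $1-ms\ge mt$ in type II. Hence
\begin{equation}\label{e:qm}
q\ge m\ge1\ \text{ in type I},\qquad q>m\ge1\ \text{ in type II}.
\end{equation}
Take two new pairs of symbols $\{x_0,x_1\}$ and $\{y_0,y_1\}$, and define the morphism
\begin{equation}\label{e:sigma}
\sigma_n:\qquad x_0\mapsto i\,1^{q-1},\qquad x_1\mapsto i\,1^{q},\qquad y_0\mapsto\text{empty word},\qquad y_1\mapsto j\,1^{m-1}.
\end{equation}
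The three nonempty images are the \emph{blocks}.

Give $x_0,x_1,y_0,y_1$ the weights $1-\xi,\ \xi,\ 1-\eta,\ \eta$. In each pair, one symbol has weight less than $\frac12$. Let $s_{n+1}>t_{n+1}$ be these two weights. We rename the symbol of weight $s_{n+1}$ as $\hA$ and its partner as $\ha$, and the symbol of weight $t_{n+1}$ as $\hB$ and its partner as $\hb$. Both sets of names will be used for the half-letters of level $n+1$. In this way $\sigma_n$ maps alternating words to ternary words. In particular, it restricts to a substitution on $\{1,2,3\}$, whose incidence matrix we call $M_n$. Put
\[
M_{[0,n)}=M_0\cdots M_{n-1},\qquad\Theta_n=\theta_0\cdots\theta_{n-1}.
\]

\begin{lemma}\label{l:algo}
The algorithm is well defined. For all $n$, we have $M_n\in\operatorname{GL}_3(\Z)$ and $\Theta_nM_{[0,n)}\balpha^{(n)}=\balpha$, and the column sums of $\Theta_nM_{[0,n)}$ are at most $6$.
\end{lemma}

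\begin{proof}
By \eqref{e:q}, we have
\begin{equation}\label{e:ones}
1-s=\theta(q-1+\xi)+\theta\eta(m-1),
\end{equation}
and therefore
\begin{equation}\label{e:mean}
\balpha^{(n)}/\theta=\bp(\sigma_n(x_0))+\xi\,\be_1+\eta\,\bp(\sigma_n(y_1)).
\end{equation}
The three vectors on the right form a basis of $\Z^3$. So $1,\xi,\eta$ are rationally independent. It follows that there is no tie in the renaming and that $\balpha^{(n+1)}$ is totally irrational.

A letter spelled with $x_\epsilon$ and $y_{\epsilon'}$, in either order, has an image with Parikh vector $\bp(\sigma_n(x_0))+\epsilon\,\be_1+\epsilon'\bp(\sigma_n(y_1))$. The letters $1,2,3$ correspond to three of the four points $(\epsilon,\epsilon')\in\{0,1\}^2$, so $M_n$ is unimodular. The average of these three points with the weights $\balpha^{(n+1)}$ is $(\xi,\eta)$. So $\theta M_n\balpha^{(n+1)}=\balpha^{(n)}$ by \eqref{e:mean}.

Let $\ell_1,\ell_2,\ell_3$ be the column sums of $\Theta_nM_{[0,n)}$. They satisfy $\sum_e\alpha^{(n)}_e\ell_e=1$. Each of $\theta$, $\theta(m-1)$ and $\theta(q-1)$ is at most $1-s$, by \eqref{e:qm}, \eqref{e:ones} and the fact that $1$ is the most frequent letter. Since $\theta<\frac12$, the column sums at level $n+1$ are at most
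\[
\theta\ell_i+\theta(q+m-1)\ell_1+\theta\ell_j\le\theta\ell_i+3(1-s)\ell_1+\ell_j/2\le3+\ell_j/2 .
\]
The last claim follows by induction.
\end{proof}

\begin{remark}
For instance, let $\beta\approx3.104$ be the real root of $X^3-3X^2-1$. The point $s=1/(\beta-1)$, $t=s/\beta$ is fixed by the algorithm. Each step is of type I with $m=q=2$, and the substitution is $1\mapsto21$, $2\mapsto3121$, $3\mapsto31211$.
\end{remark}

\subsection{Bounding the discrepancy}
For an alternating word $w$ of level $n$, put
\[
\delta(w)=(\delta_1(w),\delta_2(w))=\big((1-s)|w|_{\hA}-s|w|_{\ha},\ (1-t)|w|_{\hB}-t|w|_{\hb}\big).
\]
If $w$ is ternary, then
\begin{equation}\label{e:delta}
\bp(w)-|w|\,\balpha^{(n)}=\big(-\delta_1(w),\ \delta_1(w)-\delta_2(w),\ \delta_2(w)\big).
\end{equation}
Let $\mathcal Z$ be the compact set of two-sided alternating sequences that have $\ha$ or $\hA$ at index $0$. Each $\sigma_n$ acts continuously on $\mathcal Z$, the image of the nonnegative half being placed at index~$0$. For $z\in\mathcal Z$, let $\br_n(z)$ be the column vector whose entries are the suprema of $|\delta_1(w)|$ and of $|\delta_2(w)|$ over the alternating factors $w$ of $z$.

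With step $n$ we associate the nonnegative matrix and vector
\[
G_n=\begin{pmatrix}s&1-ms\\ t&\mu\end{pmatrix},\qquad
\bg_n=\begin{pmatrix}1-s+(1-ms)\eta\\ \gamma\end{pmatrix},
\]
where
\[
(\mu,\gamma)=\big(1-mt,\ (m-1)t+(1-mt)\eta\big)\ \text{ in type I},\qquad(\mu,\gamma)=(mt,\ 1-t)\ \text{ in type II}.
\]
The first column displayed is attached to the pair $\{x_0,x_1\}$ and the second one to $\{y_0,y_1\}$. \emph{By convention, the two columns of $G_n$ are exchanged when $\{y_0,y_1\}$ is the pair renamed $\{\ha,\hA\}$.} Let $F_n(\br)=G_n\br+\bg_n$. Inequalities between vectors are understood entrywise.

\begin{lemma}\label{l:width}
If $z'\in\mathcal Z$ and $\br_{n+1}(z')$ is finite, then $\br_n(\sigma_n(z'))\le F_n(\br_{n+1}(z'))$.
\end{lemma}

\begin{proof}
Let $z=\sigma_n(z')$. A \emph{cut} is a position between two half-letters. Let $D_x,D_y$ be functions on the cuts of $z'$ such that $D_x$ increases by $\epsilon-\xi$ across $x_\epsilon$, $D_y$ increases by $\epsilon-\eta$ across $y_\epsilon$, and they do not change otherwise. Their oscillations $r_x,r_y$ are the two entries of $\br_{n+1}(z')$. In the same way, $\br_n(z)$ consists of the oscillations of functions $D_1,D_2$ on the cuts of $z$, with increments $\delta_1,\delta_2$.

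We have $\delta(1)=(-s,-t)$ and $\delta(\sigma_n(y_1))=(1-ms,\pm\mu)$. By \eqref{e:mean} and \eqref{e:delta},
\begin{equation}\label{e:deltax}
\delta(\sigma_n(x_\epsilon))=(\epsilon-\xi)\,\delta(1)-\eta\,\delta(\sigma_n(y_1)),\qquad
\delta(\sigma_n(y_\epsilon))=\epsilon\,\delta(\sigma_n(y_1)).
\end{equation}
Hence, at corresponding cuts of $z$ and $z'$ and up to an additive constant,
\begin{equation}\label{e:cuts}
(D_1,D_2)=D_x\,\delta(1)+(D_y-\chi\eta)\,\delta(\sigma_n(y_1)),
\end{equation}
where $\chi=0$ in front of a symbol $x_\epsilon$ and $\chi=1$ in front of a symbol $y_\epsilon$.

Both capitals occur infinitely often in each half of $z$, since $r_y$ is finite. The function $D_1$ jumps by $1-s$ across each $\hA$ and is nonincreasing elsewhere. So its oscillation is at most $1-s$ plus its oscillation over the cuts in front of an $\hA$. These cuts are the beginnings of blocks, and \eqref{e:cuts} gives the bound
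\[
1-s+s\,r_x+(1-ms)(r_y+\eta).
\]
Likewise, the oscillation of $D_2$ is at most $1-t$ plus its oscillation over the beginnings of the blocks that start with $3$. In type II these are the blocks $\sigma_n(x_\epsilon)$, and we get $1-t+t\,r_x+mt\,r_y$. In type I they are the blocks $\sigma_n(y_1)$. Since $D_y$ jumps by $1-\eta$ across $y_1$, its oscillation over the cuts in front of $y_1$ is at most $r_y-1+\eta$. We get $1-t+t\,r_x+(1-mt)(r_y-1+\eta)$. These are the announced bounds.
\end{proof}

For $n\ge1$, call step $n$ \emph{regular} if $m\ge2$, and \emph{exceptional} otherwise. Since $s<\frac12$, an exceptional step is of type II and has $s+t>\frac12$. Put
\[
K_n=[0,57]\times[0,66]\ \text{ if step $n$ is regular},\qquad K_n=[0,66]\times[0,62]\ \text{ if it is exceptional}.
\]

\begin{lemma}\label{l:box}
The row sums of $G_n$ are at most $1$ for all $n\ge0$. We have $F_n(K_{n+1})\subset K_n$ for $n\ge1$, and $F_0(K_1)\subset[0,68]\times[0,67]$.
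\end{lemma}

\begin{proof}
The first row sum is $1-(m-1)s$. The second one is $1-(m-1)t$ in type I. In type II it is $(m+1)t<\frac{m+1}{2m}$, because $2t<s+t\le1/m$. Since $\bg_n\le(2,1)$, the claims on the row sums and on $F_0$ follow.

Let step $n$ be regular. In both types $s>\frac1{2m+2}$, so $(m-1)s\ge\frac16$. Hence the first entry of $F_n$ on $[0,66]^2$ is at most $\frac56\cdot66+2=57$. For the second entry, it is enough to check that $\gamma\le5(1-t-\mu)$. In type II, this holds because $1-t-\mu\ge\frac14$. In type I, we have $1-ms<s<2\theta$, so that
\[
(1-mt)\eta=\Big(m+\frac{1-ms}{\theta}\Big)t\le(m+2)t
\qquad\text{and}\qquad\gamma\le(2m+1)t\le5(m-1)t .
\]

Let step $n$ be exceptional. A point of $K_{n+1}$ whose coordinates attached to the two pairs are $r_x,r_y$ is mapped to
\[
\Big(s\,r_x+(1-s)r_y+\frac{s(1-s)}t,\quad t(r_x+r_y-1)+1\Big).
\]
We have $1<2s+2t<s+4t$, so $s(1-s)/t<4s$. One of $r_x,r_y$ is at most $62$, and $s<1-s$. So the first entry is at most $(66-4s)+4s=66$. If step $n+1$ is regular, the second entry is at most $\frac12\cdot122+1=62$. If step $n+1$ is exceptional, we use that $\xi$ and $\eta$ are congruent modulo $1$ to the positive numbers $\frac{1-s}t-1$ and $\frac st-1$. This gives
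\[
\tfrac12<s_{n+1}+t_{n+1}\le\xi+\eta\le\tfrac1t-2 .
\]
Hence $t<\frac25$, and the second entry is at most $\frac25\cdot127+1<62$.
\end{proof}

We can now construct the sequences. They are fixed for the rest of the paper.

\begin{proposition}\label{p:tower}
There are two-sided ternary sequences $z^{(n)}$, $n\in\N$, such that $z^{(n)}=\sigma_n(z^{(n+1)})$ and
\[
\big\|\bp(w)-|w|\,\balpha^{(n)}\big\|\le135\qquad\text{for every ternary factor $w$ of $z^{(n)}$}.
\]
\end{proposition}

\begin{proof}
For $k\ge1$, interleave two Sturmian sequences, with $\hA$ of frequency $s_k$ and $\hB$ of frequency $t_k$. This gives $z^{(k,k)}\in\mathcal Z$ with $\br_k(z^{(k,k)})\le(1,1)$. For $n<k$, put $z^{(n,k)}=\sigma_n(z^{(n+1,k)})$. Lemmas~\ref{l:width} and~\ref{l:box} give $\br_n(z^{(n,k)})\le(68,67)$. By a diagonal argument, there is a sequence of values of $k$ along which $z^{(n,k)}$ converges for every $n$. The limits $z^{(n)}$ satisfy the same relations and the same bounds, and we conclude by \eqref{e:delta}.
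\end{proof}

Lemma~\ref{l:box} also implies that the algorithm always converges strongly.

\begin{proposition}\label{p:conv}
The products $G_kG_{k+1}\cdots G_{n-1}$ tend to $0$ as $n\to\infty$, for every $k\ge0$. Consequently, the linear maps $\pi_{\balpha}M_{[0,n)}$ tend to $0$.
\end{proposition}

\begin{proof}
We may assume $k\ge1$. Let $(f_n,f_n')=(1,1)\,G_k\cdots G_{n-1}$. The partial sums of the series $\sum_{n\ge k}(f_n,f'_n)\,\bg_n$ are the numbers $(1,1)\,F_k\circ\dots\circ F_n(\mathbf0)$. So this series converges, by Lemma~\ref{l:box}. The first entry of $\bg_n$ exceeds $\frac12$, hence $f_n\to0$. The row sums being at most~$1$, the sequence $f_n+f'_n$ is nonincreasing. So $f'_n$ has a limit $c$.

Suppose that $c>0$. Then $\gamma_n\to0$. Since $\gamma>\frac12$ in type II, all steps are eventually of type~I. In type I we have $\mu>\frac12$ and $\gamma\ge\eta/2$, so $\eta_n\to0$. The entry of $(f_{n+1},f'_{n+1})$ attached to the pair $\{y_0,y_1\}$ is at least $f'_n/2$. For large $n$ it therefore cannot be $f_{n+1}$, and this pair is renamed $\{\hb,\hB\}$. It follows that $t_{n+1}=\eta_n=t_n/\theta_n>2t_n$ for all large $n$, which is absurd. Thus $c=0$.

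If $w$ is a ternary word of level $n+1$, it contains as many symbols $x_\epsilon$ as symbols $y_\epsilon$. So \eqref{e:deltax} gives $|\delta(\sigma_n(w))|\le G_n|\delta(w)|$, where absolute values are taken entrywise and each $\delta$ is computed at its own level. With \eqref{e:delta}, this shows that $\pi_{\balpha}M_{[0,n)}\be_e\to\mathbf0$ for each letter~$e$.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:fair}}\label{s:proof}

Two things remain to be bounded: the factor complexity, in Section~\ref{ss:complexity}, and the area of the Rauzy fractal, in Sections~\ref{ss:cost} and~\ref{ss:area}. In order to treat both theorems at once, we fix $n_0\ge0$ and any substitution $\psi$ on $\{1,2,3\}$ with incidence matrix $M_{[0,n_0)}$. We let $u^{(n)}$ be the nonnegative half of $z^{(n)}$, and we put
\[
u^\psi=\psi(u^{(n_0)}),\qquad\varphi_n=\psi\circ\sigma_{n_0}\circ\dots\circ\sigma_{n-1}\quad(n>n_0).
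\]
The morphism $\varphi_n$ is defined on half-letters and takes ternary values. On ternary words it has incidence matrix $M_{[0,n)}$, and $u^\psi=\varphi_n(u^{(n)})$. For Theorem~\ref{t:main} we shall take $n_0=0$ and $\psi=\mathrm{id}$.

\subsection{Upper bound for the factor complexity}\label{ss:complexity}
An alternating factor $w$ of $z^{(n)}$ is \emph{special} for a pair of half-letters if it can be followed in $z^{(n)}$ by both members of this pair. We speak of $\ha$-special and $\hb$-special factors, or of $x$-special and $y$-special factors. The empty word is special for both pairs, since all three letters occur in $z^{(n)}$. Two words are \emph{comparable} if one is a suffix of the other.

\begin{lemma}\label{l:special}
Any two factors of $z^{(n)}$ that are special for the same pair are comparable.
\end{lemma}

\begin{proof}
In this proof, $\lambda(w)$ denotes the number of half-letters of $w$. Write $z=z^{(n)}$, $z'=z^{(n+1)}$ and $\sigma=\sigma_n$. A \emph{past} is a left-infinite alternating word. A \emph{past of $z'$} is the part of $z'$ to the left of a cut.

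\smallskip\noindent
\emph{Common suffixes.} The \emph{tail} of a word is its longest suffix without capitals. Let $S_x$ and $S_y$ be the tails of $\sigma(x_0)$ and $\sigma(y_1)$. Their lengths are $2q-1$ and $2m-2$ in type I, and $2q-2$ and $2m-1$ in type II. So \eqref{e:qm} says exactly that $S_y$ is a proper suffix of $S_x$.

If a past $\zeta$ ends with $x_0$, $x_1$ or $y_1$, then the tail of $\sigma(\zeta)$ has length $\lambda(S_x)$, $\lambda(S_x)+2$ or $\lambda(S_y)$, respectively. If $\zeta$ ends with $y_0$, this tail has length at least $\lambda(S_x)$. All these tails are suffixes of $\cdots\ha\hb\ha\hb$. Hence, for $c\in\{x,y\}$:
\begin{itemize}
\item[($*$)] if two pasts end with $c_0$ and $c_1$ respectively, then the longest common suffix of their images is $S_c$.
\end{itemize}

Put $E_x=\sigma(x_0)$ and $E_y=\hA$. For a $c$-special factor $v$ of $z'$, let
\[
\widehat v=S\,\sigma(v)\,E_c,
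\]
where $S$ is $S_x$ or $S_y$ according to the pair of the half-letters that can precede $vc_0$ in an alternating word. By ($*$), the word $\widehat v$ is a suffix of $\sigma(\zeta v)E_c$ whenever $\zeta vc_0$ is a past. In particular, if two $c$-special factors $v,v'$ are comparable, then so are $\widehat v$ and $\widehat{v'}$. We also have:
\begin{itemize}
\item[($**$)] if $\zeta c_0$ and $\zeta'c_1$ are pasts of $z'$, then any common suffix of $\sigma(\zeta)E_c$ and $\sigma(\zeta')E_c$ is a suffix of $\widehat v$ for some $c$-special factor $v$.
\end{itemize}
Indeed, by ($*$), one can take for $v$ the longest common suffix of $\zeta$ and $\zeta'$, or a long enough suffix if $\zeta=\zeta'$.

\smallskip\noindent
\emph{Every $\ha$-special factor $w$ of $z$ is a suffix of $\widehat v$ for some $x$-special $v$.}
If $w$ has no capital, then $w\ha\hb$ is a factor without capitals, so $\lambda(w)\le\lambda(S_x)$. Thus $w$ is a suffix of $E_x$, and we take $v$ empty. Otherwise, consider an occurrence of $w\hA$ and one of $w\ha$. By looking at the last capital of $w$, we see that the two occurrences of $w$ end at the same offset in blocks that start with the same letter. The first block ends there and the second does not. These blocks are therefore $\sigma(x_0)$ and $\sigma(x_1)$, and ($**$) applies.

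\smallskip\noindent
\emph{Every $\hb$-special factor $w$ of $z$ is a suffix of $\widehat v$ for some $y$-special $v$.}
We may assume that $w$ is nonempty. Then $w=w'\hA$, and $w'$ occurs in front of a block starting with $2$ and in front of a block starting with $3$. One of these blocks is $\sigma(y_1)$, and the other is the image of $x_0$ or $x_1$. So $w'$ is a common suffix of $\sigma(\zeta')$ and $\sigma(\zeta y_\epsilon)$, for some pasts $\zeta'y_1$ and $\zeta y_\epsilon$ of $z'$. If $\epsilon=0$, then ($**$) applies. If $\epsilon=1$, we write $\sigma(\zeta')=\sigma(\zeta'y_0)$, and ($*$) shows that $w'$ is a suffix of $S_y$. Then $w$ is a suffix of $S_x\hA$, and we take $v$ empty.

\smallskip\noindent
\emph{Descent.} For a nonempty special factor $w$, choose $v$ as above of minimal length. We claim that $\lambda(v)<\lambda(w)$. This is clear if $v$ is empty. Otherwise, let $v'$ be $v$ without its first half-letter. The words $w$ and $\widehat{v'}$ are comparable, so $\lambda(w)>\lambda(\widehat{v'})$ by minimality. Moreover $\lambda(\sigma(v')E_c)\ge\lambda(v')+1$, because each $x_\epsilon$ has an image of length at least $2$ and $v'c_0$ is alternating. This proves the claim.

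If the lemma fails, then at some level there are two distinct factors $w_1,w_2$ of equal length that are special for the same pair. Choose them of minimal length among all levels. The corresponding factors $v_1,v_2$ of the next level are shorter and are special for the same pair, so they are comparable. Then $\widehat{v_1}$ and $\widehat{v_2}$ are comparable, and $w_1=w_2$, a contradiction.
\end{proof}

The second part of the next proof is the covering argument of Gheeraert \cite{Ghe}.

\begin{proposition}\label{p:complexity}
For all $n\ge0$ and $k\ge1$, we have $p_{u^{(n)}}(k)\le2k+1$ and $p_{u^\psi}(k)\le2k+|\psi(123)|$.
\end{proposition}

\begin{proof}
For a ternary factor $w$ of $z^{(n)}$, let $\rho(w)$ be the number of letters that can follow it. Then $\rho(w)-1$ is the number of true statements among ``$w$ is $\ha$-special'' and ``$w\hA$ is $\hb$-special''. By Lemma~\ref{l:special},
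\begin{equation}\label{e:code}
\sum_{w\in W}(\rho(w)-1)\le2
\end{equation}
for every set $W$ of pairwise incomparable ternary factors of $z^{(n)}$. Taking for $W$ the factors of a given length gives the first bound.

A \emph{covering} of length $k$ is a pair $(w,l)$, where $w$ is a nonempty ternary factor of $z^{(n_0)}$, $0\le l<|\psi(w_0)|$, and the index $l+k-1$ of $\psi(w)$ lies in the image of the last letter of $w$. Every factor of length $k$ of $u^\psi$ equals $\psi(w)_{[l,l+k)}$ for some covering. There are $|\psi(123)|$ coverings of length $1$. A covering of length $k$ has a unique extension of length $k+1$, unless $l+k=|\psi(w)|$, in which case it has $\rho(w)$ extensions. In the latter case $w$ determines $l$, and $|\psi(w)|-|\psi(w_0)|<k\le|\psi(w)|$, so the words $w$ concerned are pairwise incomparable. By \eqref{e:code}, the number of coverings increases by at most $2$ from length $k$ to length $k+1$.
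\end{proof}

\subsection{The cost of a transposition}\label{ss:cost}
For ternary words $v,w$ with the same Parikh vector, let
\[
\dist(v,w)=\card\{0\le k\le|v| : \bp(v_{[0,k)})\ne\bp(w_{[0,k)})\}.
\]
This is the number of heights at which the two broken lines differ. It satisfies the triangle inequality, and it is unchanged when a common prefix or suffix is added. For $n>n_0$, let
\[
c_n=\max_{e,e'\in\{1,2,3\}}\dist\big(\varphi_n(ee'),\varphi_n(e'e)\big).
\]
The words $\varphi_n(e)$ have mean length $1/\Theta_n$. We show that $c_n$ is negligible in comparison. Comparing the images of $ee'$ and $e'e$ is the idea behind the balanced pair algorithm for Pisot substitutions; see \cite{SS02}.

\begin{proposition}\label{p:cost}
We have $\Theta_nc_n\to0$ as $n\to\infty$.
\end{proposition}

\begin{proof}
Let $n>n_0$. A \emph{flip across} a half-letter $e$ exchanges its two neighbours, when they are different. It is thus $\hA e\ha\leftrightarrow\ha e\hA$ or $\hB e\hb\leftrightarrow\hb e\hB$. Its \emph{cost} $\omega_e$ is the distance between the images of these two words under $\varphi_n$. Put
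\[
U=(1-t)\omega_{\hb}+t\omega_{\hB},\qquad V=(1-s)\omega_{\ha}+s\omega_{\hA},\qquad J=\omega_{\hA}+\omega_{\hB}-\omega_{\ha}-\omega_{\hb}.
\]
So $U$ is the mean cost of moving the pair $\{\ha,\hA\}$, and $V$ is that of moving $\{\hb,\hB\}$. Primes will denote the same quantities at level $n+1$. We claim that
\begin{equation}\label{e:UV}
\theta\,(U',V')\le(U,V)\,G_n .
\end{equation}
Since $\varphi_{n+1}=\varphi_n\circ\sigma_n$, we can bound the cost of a flip of level $n+1$ by decomposing its image under $\sigma_n$ into flips of level $n$. When two decompositions are available, any convex combination of their costs is an upper bound.

The transposition $12\leftrightarrow21$ is a flip across $\hb$, and $23\leftrightarrow32$ is a flip across $\hA$. The transposition $13\leftrightarrow31$ can be carried out in two ways:
\[
\ha\hb\hA\hB\to\hA\hb\ha\hB\to\hA\hB\ha\hb\qquad\text{or}\qquad\ha\hb\hA\hB\to\ha\hB\hA\hb\to\hA\hB\ha\hb .
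\]
So it costs at most $\omega_{\ha}+\omega_{\hb}+\kappa J$, for every $\kappa\in[0,1]$.

\smallskip\noindent
$\bullet$ \emph{Moving the pair $\{x_0,x_1\}$.} One passes from $\sigma_n(x_1y_\epsilon x_0)$ to $\sigma_n(x_0y_\epsilon x_1)$ by moving a letter $1$ across one letter $i$ and $\epsilon$ letters $j$. The frequencies of $i$ and $j$ are $\theta$ and $\theta\eta$. Taking $\kappa=s$, we get in both types
\[
\theta\big((1-\eta)\omega'_{y_0}+\eta\,\omega'_{y_1}\big)\le(s-t)\omega_{\hb}+t(\omega_{\ha}+\omega_{\hb}+sJ)=sU+tV .
\]

\smallskip\noindent
$\bullet$ \emph{Moving the pair $\{y_0,y_1\}$.} Let $k=q+\epsilon$. We must pass from $\sigma_n(y_1x_\epsilon y_0)=j\,1^{m-1}\,i\,1^{k-1}$ to $\sigma_n(y_0x_\epsilon y_1)=i\,1^{k-1}\,j\,1^{m-1}$. By \eqref{e:q}, the mean of $\theta(k-m)$ for the weights $1-\xi,\xi$ is $1-ms$.

In type I, start from $3\,1^{m-1}\,2\,1^{k-1}$. Move $\hB$ to the right, across $m-1$ half-letters $\ha$ and then across $\hA$. This gives $2\,1^{m-1}\,3\,1^{k-1}$. Then move the letter $3$ across $k-m$ letters $1$. Taking $\kappa=t$, we get
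\begin{align*}
\theta\big((1-\xi)\omega'_{x_0}+\xi\,\omega'_{x_1}\big)&\le\theta\big((m-1)\omega_{\ha}+\omega_{\hA}\big)+(1-ms)(\omega_{\ha}+\omega_{\hb}+tJ)\\
&=(1-ms)U+(1-mt)V,
\end{align*}
because $\theta m+1-ms=1-mt$ and $\theta+(1-ms)t=s(1-mt)$.

In type II, start from $2\,1^{m-1}\,3\,1^{k-1}$. The half-letter $\hB$ must move $m$ times to the left, and the second $\hA$ must move $k-m\ge1$ times to the right. If $\hB$ moves first, the cost is $m\omega_{\ha}+(k-m)\omega_{\hb}+(\omega_{\hA}-\omega_{\ha})$. If $\hA$ moves first, it is $m\omega_{\ha}+(k-m)\omega_{\hb}+(\omega_{\hB}-\omega_{\hb})$. We give these two ways the weights $ms$ and $1-ms$. As $\theta=t$, we get
\begin{align*}
\theta\big((1-\xi)\omega'_{x_0}+\xi\,\omega'_{x_1}\big)&\le mt\,\omega_{\ha}+(1-ms)\omega_{\hb}+mst(\omega_{\hA}-\omega_{\ha})+(1-ms)t(\omega_{\hB}-\omega_{\hb})\\
&=(1-ms)U+mt\,V .
\end{align*}

\smallskip
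This proves \eqref{e:UV}. With the level restored in the notation, Proposition~\ref{p:conv} now gives $\Theta_n(U_n+V_n)\to0$.

It remains to pass from mean costs to maximal costs. The decompositions above, with $\kappa=0$ and with $\hB$ moving first, show that every flip of level $n+1$ has a cost $\omega'\le(q+1)(\omega_{\ha}+\omega_{\hb})+\omega_{\hA}$. We have $\theta(q+1)\le2$ by \eqref{e:ones}. Since $n\ge1$, we also have $\omega_{\ha}\le2V$, $\omega_{\hb}\le2U$ and $\theta\omega_{\hA}\le s\omega_{\hA}\le V$. Hence $\theta\omega'\le5(U+V)$. A transposition takes at most two flips, so $\Theta_{n+1}c_{n+1}\le10\,\Theta_n(U_n+V_n)\to0$.
\end{proof}

\subsection{The area of the Rauzy fractal}\label{ss:area}

\begin{proposition}\label{p:area}
The sequence $u^\psi$ has finite discrepancy, and $\Leb(R(u^\psi))\le1$.
\end{proposition}

\begin{proof}
Fix $n>n_0$, and write $M=M_{[0,n)}$, $\pi=\pi_{\balpha}$ and $\pi'=\pi_{\balpha^{(n)}}$. Let $Q$ be the closed ball of radius $135$ centred at $\mathbf0$ in $\bone^\perp$. All implied constants in this proof are absolute.

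By Lemma~\ref{l:algo}, the kernel of $\pi M$ is $\R\balpha^{(n)}$. So $\pi M=\pi M\pi'$, and $\pi M$ restricts to a bijection of $\bone^\perp$. Every prefix of $u^\psi$ has the form $\varphi_n(v)w$, where $v$ is a prefix of $u^{(n)}$ and $w$ is a prefix of the image of a letter. By Proposition~\ref{p:tower}, the discrepancy is finite and
\begin{equation}\label{e:incl}
R:=R(u^\psi)\subset\bigcup_{e\in\{1,2,3\}}\ \bigcup_{w\text{ prefix of }\varphi_n(e)}\big(\pi MQ-\pi\bp(w)\big).
\end{equation}

For $\bx\in\bone^\perp$ and an integer $L\ge1$, let $N(\bx,L)$ be the number of points $\bq\in\Z^3$ of height in $[0,L)$ such that $\bx-\pi\bq\in R$. The integer points of a given height form a coset of $\Lambda$. So the mean of $N(\bx,L)$ over $\bx\in\bone^\perp/\Lambda$ is $L\Leb(R)$. We shall prove that
\begin{equation}\label{e:count}
N(\bx,L)\le L+O\big((\Theta_nL+1)\,c_n\big)\qquad\text{for all }\bx .
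\end{equation}
Letting $L\to\infty$ gives $\Leb(R)\le1+O(\Theta_nc_n)$, and Proposition~\ref{p:cost} then ends the proof.

An \emph{edge} is a segment from $\bq'\in\Z^3$ to $\bq'+\be_e$. Its \emph{image} is the broken line with vertices $M\bq'+\bp(w)$, where $w$ runs over the prefixes of $\varphi_n(e)$. Let $\bx'\in\bone^\perp$ satisfy $\pi M\bx'=\bx$. Call $\bq'$, and the edges starting from it, \emph{close} if $\|\bx'-\pi'\bq'\|\le136$. Every point $\bq$ counted by $N(\bx,L)$ is a vertex of the image of a close edge. Indeed, choose $e$ and $w$ such that $\bx-\pi\bq$ lies in the corresponding set of \eqref{e:incl}. Since $M$ is unimodular, $\bq=M\bq'+\bp(w)$ with $\bq'\in\Z^3$. Then $\pi M(\bx'-\pi'\bq')\in\pi MQ$, so $\bx'-\pi'\bq'\in Q$.

Let $h(\by)=\langle\bone,M\by\rangle$. By Lemma~\ref{l:algo}, we have $\Theta_nh(\balpha^{(n)})=1$ and $0<\Theta_nh(\be_e)\le6$. So every close point satisfies
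\begin{equation}\label{e:height}
\Theta_nh(\bq')=\langle\bone,\bq'\rangle+\Theta_nh(\bx')+O(1).
\end{equation}
There are $O(1)$ close points of each height. Hence only $O(\Theta_nL+1)$ close edges have an image that meets the heights $[0,L)$.

Let $\Gamma'$ be the two-sided broken line of $z^{(n)}$ through $\mathbf0$, translated by a vector of $\Lambda$ at distance at most $1$ from $\bx'$. All its vertices are close. Its image $\Gamma$ has exactly one vertex at each integer height. To obtain \eqref{e:count}, it is therefore enough to show that the image of a close edge has $O(c_n)$ vertices outside $\Gamma$.

Consider a close edge from $\bq'$ to $\bq'+\be_e$. Let $\bq_-$ and $\bq_+$ be the vertices of $\Gamma'$ of heights $\langle\bone,\bq'\rangle-C$ and $\langle\bone,\bq'\rangle+C$. By \eqref{e:height}, for a large enough absolute integer $C$ we have
\begin{equation}\label{e:range}
h(\bq_-)\le h(\bq')\le h(\bq'+\be_e)\le h(\bq_+).
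\end{equation}
The points $\bq_\pm$ are at distance $O(1)$ from $\bq'$. So the edge and the part of $\Gamma'$ between $\bq_-$ and $\bq_+$ lie in a box with integer corners and sides of length $O(1)$. Extend each of them to a path of edges from the lowest corner of the box to the highest one. The two paths spell words of length $O(1)$ with the same Parikh vector, so they differ by $O(1)$ transpositions of adjacent letters. Their images thus differ at only $O(c_n)$ heights. By \eqref{e:range}, a vertex of the image of the edge lying at any other height belongs to $\Gamma$.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $n_0=0$ and $\psi=\mathrm{id}$. By Propositions~\ref{p:area} and~\ref{p:partition}, there is a bounded natural coding $u$ of $T_{\balpha}$ with $\mathcal L(u)\subset\mathcal L(u^{(0)})$. It satisfies $\Delta_{\balpha}(u)\le135$ by Proposition~\ref{p:tower}, and $p_u(n)\le2n+1$ by Proposition~\ref{p:complexity}. Lemma~\ref{l:rauzygraph} then shows that $p_u(n)=2n+1$ for all $n$ and that all factors have finite discrepancy. The dynamical properties are those recalled after Definition~\ref{d:nc}.
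\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:all}]
Approximate $\balpha$ by totally irrational frequency vectors, and let $u$ be an accumulation point of the sequences given by Theorem~\ref{t:main}. Both bounds can be tested on finite prefixes, so they hold for $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fair}]
By \cite[Proposition~3.10]{BCCSY}, we have $\Delta^*_{\balpha}\le\frac34-\frac14\min_i\alpha_i<\frac34$. So the last assertion follows from the first. It is enough to obtain the bound $\Delta^*_{\balpha}+3\eps$ for $0<\eps<\frac1{12}$.

Choose a sequence $w$ with $\Delta_{\balpha}(w)\le\Delta^*_{\balpha}+\eps$. By Proposition~\ref{p:conv}, there is $n_0$ such that $M=M_{[0,n_0)}$ satisfies $\|\pi_{\balpha}M\by\|\le\eps$ whenever $\|\by\|\le135$. For each letter $e$, let $\psi(e)$ be the prefix of $w$ of length $\langle\bone,M\be_e\rangle$. The integer vectors $\bp(\psi(e))$ and $M\be_e$ have the same height, and their projections differ by at most $\Delta^*_{\balpha}+2\eps<1$. So they are equal, and $\psi$ has incidence matrix $M$.

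Every prefix of $u^\psi$ is the image of a prefix of $u^{(n_0)}$ followed by a prefix of $w$. As in \eqref{e:incl}, it follows that $R=R(u^\psi)$ lies in the ball of radius $\Delta^*_{\balpha}+2\eps$ centred at $\mathbf0$. Since $\Delta^*_{\balpha}+3\eps<1$, the ball of radius $\eps$ centred at $\mathbf0$ meets no translate $R+\bn$ with $\bn\in\Lambda\setminus\{\mathbf0\}$. It is therefore contained in $R$. By Propositions~\ref{p:area} and~\ref{p:partition}, some point of this ball has a bounded natural coding $u$ with $\Delta_{\balpha}(u)\le\Delta^*_{\balpha}+3\eps$ and $\mathcal L(u)\subset\mathcal L(u^\psi)$. Finally, $p_u(n)-2n$ is bounded by Proposition~\ref{p:complexity} and nondecreasing by Lemma~\ref{l:rauzygraph}, so it is eventually constant.
\end{proof}

\section{Additional comments}\label{s:comments}

In Theorem~\ref{t:main} all factors have finite discrepancy. So, for every minimal translation of $\T^2$, the atoms of the partition and of all its dynamical refinements are bounded remainder sets, the bound holding for almost every starting point. This extends \cite[Corollary~C]{BST23} from almost every translation to all minimal ones.

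Nonexpanding seminorms for three-letter algorithms already appear in \cite{AD19,CLL17,CLL22}. In \cite{AD19,CLL22} they are combined with the recurrence of a contracting block, which holds almost everywhere. What makes a uniform statement possible here is the parameter $m$. It produces contraction even when the partial quotients are huge, while Lemma~\ref{l:special} only requires the inequalities \eqref{e:qm}.

The argument is specific to three letters. With $d-1$ interleaved binary sequences, the rows of the analogue of $G_n$ have $d-1$ entries, and we see no way of keeping their sums at most $1$ while preserving the minimal complexity. The following questions are left open.
\begin{itemize}
\item For $d\ge4$, does \emph{every} minimal translation of $\T^{d-1}$ have a bounded natural coding of complexity exactly $(d-1)n+1$?
\item What is the best constant in Theorem~\ref{t:main}? It is at least $\frac34$, by the passage to the limit of Corollary~\ref{c:all} and the optimality of the bound of \cite{Mei73}. Can the complexity $2n+1$ always be combined with fair distribution?
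\item For which cubic vectors is the algorithm eventually periodic?
\end{itemize}

\end{document}
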